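\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dv}{\operatorname{div}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{\bf\Large Harnack Inequalities for Diffusions with Incompressible Drift:
Stability, Characterization, and Weighted Kolmogorov Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad We consider evolution operators $Y+X^*AX$, where $Y$ is a measure-preserving vector field and $X$ is an arbitrary family of vector fields. On a doubling space-time, we prove that the validity of the scale-invariant Harnack inequality does not depend on the bounded measurable elliptic matrix $A$, that the inequality passes to the adjoint, and that it is equivalent to a Poincar\'e inequality with time lag together with an energy bound for cutoff functions. No sector condition, bracket condition, or group structure is assumed. This is a counterpart, covering hypoelliptic operators, of the theorems of Grigor'yan, Saloff-Coste, and Barlow--Bass--Kumagai. As an application, we obtain the Harnack inequality and H\"older continuity for Kolmogorov equations that degenerate like a Muckenhoupt weight depending on time, position, and velocity, a case raised by Nystr\"om.}
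\end{minipage}
\end{center}

\section{Introduction}

In this article, all functions and coefficients are real, and $\sup$, $\inf$, and $\osc$ are meant in the essential sense. Moser's Harnack inequality \cite{M} bounds the supremum of a nonnegative solution of $\partial_tu=\dv(A\nabla u)$ on a cylinder by its infimum on a later cylinder. Its constant depends on the measurable matrix $A$ only through the ellipticity. Grigor'yan \cite{G} and Saloff-Coste \cite{SC} explained this robustness: on a complete manifold, the parabolic Harnack inequality is equivalent to volume doubling and the Poincar\'e inequality, and both conditions survive a bounded perturbation of the coefficients. Sturm \cite{St} treated Dirichlet spaces. Barlow, Bass, and Kumagai \cite{BB,BBK} treated anomalous time scales, where a condition on cutoff functions is added; see also \cite{AB,An,EB}. Lierl and Saloff-Coste \cite{LS} and Lierl \cite{L} allowed non-symmetric forms whose skew part is controlled by a symmetric form with these properties.

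In all these results the symmetric part of the operator determines the geometry. This excludes the Kolmogorov equation
\begin{equation}\label{kolm}
\partial_tu+v\cdot\nabla_xu=\dv_v(A\nabla_vu).
\end{equation}
Its symmetric part satisfies no Poincar\'e inequality in $(x,v)$, its drift is not controlled by the energy, and its cylinders are tilted along the drift. Nevertheless, Golse, Imbert, Mouhot, and Vasseur \cite{GIMV} proved the Harnack inequality for \eqref{kolm} with measurable $A$; see also \cite{WZ,GI}. Dietert and Hirsch \cite{DH} obtained a supremum bound and a weak Harnack inequality for general rough hypoelliptic operators by comparison with a smooth operator. They assume a gain of integrability for the smooth operator, suitable smooth cutoffs, and a lower bound for a dual problem.

The following setting contains both situations. Let $M$ be a smooth manifold, regarded as space-time, with a smooth positive measure $m$. Let $X=(X_1,\dots,X_\ell)$ and $Y$ be smooth vector fields and let $t:M\to\R$ be a smooth function such that
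\[
Y^*=-Y,\qquad Yt=1,\qquad Xt=0,
\]
where adjoints are taken in $L^2(m)$. Let $d$ be a metric that induces the topology of $M$ and has compact closed balls. We assume that, for some $\beta>0$ and $\kappa\in(0,1)$,
\begin{equation}\label{geom}
\begin{gathered}
|t(y)-t(z)|\le d(y,z)^\beta\quad\text{for all }y,z\in M,\text{ and each ball }B=B(z,r)\\
\text{contains balls }B^\pm\text{ of radius }\kappa r\text{ on which }\pm[t-t(z)]>\kappa r^\beta .
\end{gathered}
\end{equation}
A measurable $\ell\times\ell$ matrix $A$, not necessarily symmetric, is \emph{elliptic} if there is $\Lambda\ge1$ such that $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ and $|A\xi|\le\Lambda|\xi|$ almost everywhere, for all $\xi\in\R^\ell$. With $X^*F:=\sum_iX_i^*F_i$, define
\[
\cL_Au:=Yu+X^*(AXu),\qquad \cL_A^*u:=-Yu+X^*(A^{T}Xu).
\]
For an open set $U$, let $\cV(U):=\{u\in L^2_\loc(U):Xu\in L^2_\loc(U)\}$. A function $u\in\cV(U)$ is a \emph{solution}, \emph{subsolution}, or \emph{supersolution} if the distribution $\cL_Au$ is zero, nonpositive, or nonnegative, respectively. The \emph{Harnack inequality} for $\cL_A$ is the following property.

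\begin{itemize}
\item[(H)] For each $\tau\in(0,1)$ there are $K,C\ge1$ as follows. Let $B$ be a ball of radius $r$, and let $s_0<s_1<s_2<s_3<s_4\le\infty$ satisfy $\min\{s_1-s_0,\,s_3-s_2\}\ge\tau r^\beta$. Then each nonnegative solution $u$ in $KB\cap\{s_0<t<s_4\}$ satisfies
\[
\sup_{B\cap\{s_1<t<s_2\}}u\le C\inf_{B\cap\{s_3<t<s_4\}}u,
\]
provided that both sets are nonempty.
\end{itemize}
For $\cL_A^*$, the same definition is used with $(Y,t)$ replaced by $(-Y,-t)$. If $M=\R\times N$ for a complete Riemannian manifold $N$, $\beta\ge2$, and $d=\max\{|t-t'|^{1/\beta},d_N^{2/\beta},d_N\}$, then (H) is, up to chaining, the usual parabolic Harnack inequality with time scale $\max\{r^2,r^\beta\}$. For \eqref{kolm}, the balls are comparable to kinetic cylinders, and $K$ has to depend on $\tau$.

The symmetric theory leads to two questions. As far as we know, neither has been answered for drifts that are not controlled by the energy.

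\begin{question}\label{q1}
If {\rm(H)} holds for one elliptic matrix, does it hold for all of them?
\end{question}

\begin{question}\label{q2}
Is {\rm(H)} equivalent to conditions in which $A$ does not appear?
\end{question}

To state the answer, call $\psi\in\cV(M)$ a \emph{cutoff} if $0\le\psi\le1$ and $Y\psi=X^*j+g$, where $j\in L^2$, $g\in L^1$, and $\psi$, $j$, $g$ have compact support. The pair $(j,g)$ is part of the data. The \emph{energy density} of $\psi$ is
\[
\sigma_\psi:=|X\psi|^2+|j|^2+|g|.
\]
We consider three conditions, in which $B$ is an arbitrary ball and $r$ is its radius.

\begin{itemize}
\item[(D)] There is $C_D$ such that $m(2B)\le C_Dm(B)$.
\item[(P)] For each $\tau\in(0,1)$ there are $K\ge1$ and $c>0$ as follows. Let $s\in\R$, $f\in\cV(KB)$, and $F\in L^2_\loc(KB;\R^\ell)$ satisfy $Yf\le X^*F$ in $KB$. If both
\[
B\cap\{t<s,\ f\le0\}\quad\text{and}\quad B\cap\{t>s+\tau r^\beta,\ f\ge1\}
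\]
have measure at least $\tau m(B)$, then $\int_{KB}(|Xf|^2+|F|^2)\,dm\ge cr^{-\beta}m(B)$.
\item[(C)] There are $K_0,C_0\ge1$ and $\alpha\in(0,\beta]$ such that each $B$ has a cutoff $\psi$ with $\psi=1$ on $B$, $\psi=\sigma_\psi=0$ outside $K_0B$, and
\[
\int_{B(y,\rho)}\sigma_\psi\,dm\le C_0\Big(\frac\rho r\Big)^\alpha\frac{m(B(y,\rho))}{\rho^\beta}\qquad(y\in M,\ 0<\rho\le r).
\]
\end{itemize}
Condition (P) is a weak Poincar\'e inequality with time lag. Condition (C) is a space-time version of the cutoff energy condition of Anttila \cite{An}. It holds, with $j=0$, whenever there are smooth cutoffs with $|X\psi|^2+|Y\psi|\le Cr^{-\beta}$.

\begin{theorem}\label{main}
The following statements are equivalent.
\begin{enumerate}
\item[\rm(i)] For some elliptic $A$, both $\cL_A$ and $\cL_A^*$ satisfy {\rm(H)}.
\item[\rm(ii)] {\rm(D)} holds and, for some elliptic $A$, $\cL_A$ satisfies {\rm(H)}.
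\item[\rm(iii)] {\rm(D)}, {\rm(P)}, and {\rm(C)} hold.
\item[\rm(iv)] For every elliptic $A$, both $\cL_A$ and $\cL_A^*$ satisfy {\rm(H)}.
\end{enumerate}
In each implication, the constants depend only on $\beta$, $\kappa$, the ellipticity constants, and the constants in the hypothesis.
\end{theorem}

Thus Questions \ref{q1} and \ref{q2} have affirmative answers on doubling space-times. Without (D), the answer to Question \ref{q1} is negative (see Remark \ref{nodoubling}). For symmetric diffusions, the cutoff condition can be weakened to a capacity bound \cite{EB}; we do not know whether this is possible here.

Our application concerns weights. Degenerate equations with $A_2$ weights go back to Fabes, Kenig, and Serapioni \cite{FKS} in the elliptic case, and to Chiarenza and Serapioni \cite{CS} and Guti\'errez and Wheeden \cite{GW} in the parabolic case. For $z=(t,x,v)\in\R^{1+2n}$ and $Y=\partial_t+v\cdot\nabla_x$, consider
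\begin{equation}\label{wk}
Y(\mu u)=\dv_v(wA\nabla_vu),
\end{equation}
where $A$ is elliptic. Solutions are distributional, with $u\in L^2_\loc(\mu)$ and $\nabla_vu\in L^2_\loc(w)$. Nystr\"om \cite{N} recently proved the Harnack inequality when $\mu=w$ is an $A_2$ weight of the diffusive variables alone. Weights depending on the transported variables are among the further questions listed there.

\begin{question}\label{q3}
Does the Harnack inequality hold for \eqref{wk} with Muckenhoupt weights that also depend on $(t,x)$?
\end{question}

For $z_0=(t_0,x_0,v_0)$, $T,R>0$, and $L\ge TR$, define the \emph{kinetic box}
\[
Q(z_0;T,L,R):=\{|t-t_0|<T,\ |x-x_0-(t-t_0)v_0|<L,\ |v-v_0|<R\},
\]
and let $Q(z_0;T,R):=Q(z_0;T,TR,R)$. We assume that $Y\mu=0$, so that constants solve \eqref{wk}, and that, for some $W\ge1$,
\begin{equation}\label{A2}
\mu(Q)\,\mu^{-1}(Q)\le W|Q|^2\quad\text{and}\quad w(Q)\,w^{-1}(Q)\le W|Q|^2\quad\text{for all kinetic boxes }Q.
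\end{equation}
Here $w(Q):=\int_Qw\,dz$ and $w^{-1}(Q):=\int_Qw^{-1}\,dz$. The box $Q(z;T,R)$ is \emph{intrinsic} if
\[
\Phi(z;T,R):=\frac{T\,w(Q(z;T,R))}{R^2\,\mu(Q(z;T,R))}
\]
equals $1$. We also assume that, for some $\varepsilon_0>0$ and all $z$, $T$, $R$, and $\theta\in(0,1]$,
\begin{equation}\label{scale}
\Phi(z;\theta T,R)\le W\theta^{\varepsilon_0}\Phi(z;T,R)\quad\text{and}\quad\Phi(z;T,R)\le W\theta^{\varepsilon_0}\Phi(z;T,\theta R).
\end{equation}
This is automatic if $\mu=w$. In general, it cannot be omitted (see Remark \ref{sharp}).

\begin{theorem}\label{weighted}
Assume $Y\mu=0$, \eqref{A2}, \eqref{scale}, and one of the following:
\begin{enumerate}
\item[\rm(a)] $\mu$ depends only on $v$;
\item[\rm(b)] $\mu$ and $w$ are smooth and positive.
\end{enumerate}
For each $\tau\in(0,1)$ there are $K,C\ge1$, depending only on $n$, $\Lambda$, $W$, $\varepsilon_0$, and $\tau$, with the following property. Let $Q=Q(z_0;T,R)$ be intrinsic and let $s_0<s_1<s_2<s_3<s_4$ satisfy $\min\{s_1-s_0,\,s_3-s_2\}\ge\tau T$. Then each nonnegative solution of \eqref{wk} in $Q(z_0;KT,KR)\cap\{s_0<t<s_4\}$ satisfies
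\[
\sup_{Q\cap\{s_1<t<s_2\}}u\le C\inf_{Q\cap\{s_3<t<s_4\}}u,
\]
provided that both sets are nonempty. Moreover, all solutions of \eqref{wk} are locally H\"older continuous.
\end{theorem}

In case (a), both weights are merely measurable and $w$ may depend on all variables. The choice $\mu=w=w(v)$ gives the Harnack inequality of \cite{N}; the passive diffusive variables allowed there are covered by adding dummy transported variables. Case (b) lets $\mu$ depend on $(t,x)$ as well. It is an a priori estimate: smoothness justifies the chain rule and does not enter the constants.

The main difficulty in Theorem \ref{main} is to extract functional inequalities from (H). The operator need not be sectorial, no heat kernel is given, and the symmetric part may be very degenerate. We use the fact that $\int Y(f_1f_2)\,dm=0$ eliminates the drift from a product of two subsolutions, even when their diffusion matrices differ. Applied to a resolvent of the reference operator, this gives (P). Since (D), (P), and (C) are invariant under time reversal, a forward Harnack inequality then yields the backward one.

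The article is organized as follows. In Section \ref{s2}, we first derive (H) from (D), (P), and (C) (see Theorem \ref{suff}). We then recover these conditions from (H) (see Lemmas \ref{doubling}, \ref{cutoffs}, and \ref{poincare}) and prove Theorem \ref{main}. In Section \ref{s3}, we build a metric adapted to the weights (see Lemma \ref{metric}), verify (P) (see Lemma \ref{kinP}), and prove Theorem \ref{weighted}. An explicit family of weights is given in Corollary \ref{power}.

Finally, we fix some notation. Balls are open, $KB(z,r):=B(z,Kr)$, and $f_+:=\max\{f,0\}$. Pointwise inequalities between measurable functions hold almost everywhere. The letters $c$ and $C$ denote positive constants that may change from line to line. A constant is \emph{structural} if it depends only on the standing assumptions. In Section \ref{s2}, integrals are taken with respect to $m$. Under (D), we fix $n_0>\beta$ such that $m(B(z,\rho))\ge c(\rho/r)^{n_0}m(B(z,r))$ for $\rho\le r$.

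\section{Proof of Theorem \ref{main}}\label{s2}

We begin with the chain and product rules.

\begin{lemma}\label{calc}
For $i\in\{1,2\}$, let $f_i\in\cV(U)$, $F_i\in L^2_\loc(U;\R^\ell)$, and $g_i\in L^1_\loc(U)$ satisfy $Yf_i\le X^*F_i+g_i$ in $U$.
\begin{enumerate}
\item[\rm(i)] Let $\Theta$ be a nondecreasing $C^2$ function on a closed interval containing the values of $f_1$, with $\Theta'$ and $\Theta''$ bounded. Then $X\Theta(f_1)=\Theta'(f_1)Xf_1$ and
\[
Y\Theta(f_1)\le X^*(\Theta'(f_1)F_1)+\Theta''(f_1)F_1\cdot Xf_1+\Theta'(f_1)g_1,
\]
with equality if $Yf_1=X^*F_1+g_1$.
\item[\rm(ii)] If $f_1$ and $f_2$ are bounded and nonnegative, and $f_2$, $F_2$, $g_2$ have compact support in $U$, then
\[
\int(F_1\cdot Xf_2+F_2\cdot Xf_1+g_1f_2+g_2f_1)\ge0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Work in a chart, and let $J_\varepsilon$ be convolution with a nonnegative mollifier. By Friedrichs' lemma \cite{F}, $[Z,J_\varepsilon]f\to0$ in $L^2_\loc$ for each $f\in L^2_\loc$ and each first order operator $Z$ with smooth coefficients. Hence $XJ_\varepsilon f_i\to Xf_i$ in $L^2_\loc$ and, pointwise,
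\[
YJ_\varepsilon f_i\le X^*J_\varepsilon F_i+J_\varepsilon g_i+e_{i,\varepsilon},\qquad e_{i,\varepsilon}\to0\text{ in }L^2_\loc.
\]
Multiply the first inequality by $\Theta'(J_\varepsilon f_1)$, use $aX^*F=X^*(aF)+F\cdot Xa$, and let $\varepsilon\to0$ along a sequence giving almost everywhere convergence. This proves (i). Multiplying instead by $J_\varepsilon f_2$ and $J_\varepsilon f_1$, respectively, and adding, we get
\[
Y(f_1f_2)\le X^*(f_2F_1+f_1F_2)+F_1\cdot Xf_2+F_2\cdot Xf_1+g_1f_2+g_2f_1
\]
locally, and hence in $U$. Testing with a function equal to $1$ near the supports of $f_2$, $F_2$, and $g_2$ proves (ii).
\end{proof}

In particular, $\cL_Au\le g$ implies
\begin{equation}\label{chain}
\cL_A\Theta(u)\le\Theta'(u)g-\Theta''(u)AXu\cdot Xu.
\end{equation}
Approximating $s\mapsto s_+$ by convex functions gives $Xu_+=\one_{\{u>0\}}Xu$ and $\cL_Au_+\le\one_{\{u>0\}}g$. Testing the last inequality with a function equal to $1$ near the support of $u_+$ yields the following \emph{comparison principle}: if $\lambda>0$, $(\cL_A+\lambda)u\le0$ in $U$, and $u_+$ has compact support in $U$, then $u\le0$. We also note that $\cL_A(\zeta(t)u)=\zeta(t)\cL_Au+\zeta'(t)u$ for smooth $\zeta$.

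\begin{lemma}\label{cacc}
Let $\psi$ be a cutoff such that $\psi$ and $\sigma_\psi$ have compact support in $U$, and let $0\le h\in\cV(U)$.
\begin{enumerate}
\item[\rm(i)] If $\cL_Ah\le\lambda$ for a constant $\lambda\ge0$, then $\int\psi^2|Xh|^2\le C\int h^2\sigma_\psi+C\lambda\int\psi^2h$.
\item[\rm(ii)] If $h\le N$ and $\cL_Ah\le-\Lambda^{-1}|Xh|^2$, then $\int\psi^2|Xh|^2\le C(1+N)\int\sigma_\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{calc}(i) gives $Y\psi^2=X^*(2\psi j)+2j\cdot X\psi+2\psi g$. So, if $f\ge0$ is bounded and $\cL_Af\le-q$ with $q\in L^1_\loc$, Lemma \ref{calc}(ii) yields
\begin{equation}\label{test}
\int\psi^2q\le C\int\big(\psi|Xf|\sigma_\psi^{1/2}+f\sigma_\psi\big).
\end{equation}
Taking $f=h$ and using Young's inequality proves (ii). For (i), let $\Theta$ be smooth and nondecreasing on $[0,\infty)$, equal to $s^2$ on $[0,1]$, and constant on $[2,\infty)$. By \eqref{chain} and \eqref{test} with $f=N^2\Theta(h/N)$,
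\[
\int_{\{h\le N\}}\psi^2|Xh|^2\le C\int_{\{h>N\}}\psi^2|Xh|^2+C\int\big(\psi h|Xh|\sigma_\psi^{1/2}+h^2\sigma_\psi+\lambda\psi^2h\big).
\]
Let $N\to\infty$ and use Young's inequality again.
\end{proof}

We now assume (D), (P), and (C), and fix an elliptic matrix $A$. By covering, the cutoff of a ball $B$ of radius $r$ satisfies
\begin{equation}\label{mass}
\int\sigma_\psi\le Cr^{-\beta}m(B).
\end{equation}
Put $K_1:=K_0+1$. The next lemma replaces the Sobolev inequality. Its telescoping argument is a one-sided form of the passage from a cutoff energy bound to a cutoff Sobolev inequality in \cite{An}.

\begin{lemma}\label{small}
There are structural constants $\gamma_0,\nu\in(0,1)$ and $C$ as follows. Let $B$ have radius $r$, and let $h\ge0$ be a subsolution in $K_1B$ with $m(K_1B\cap\{h>0\})\le\gamma m(B)$, where $0<\gamma\le\gamma_0$. Then
\[
\int_B\big(|Xh|^2+r^{-\beta}h^2\big)\le C\gamma^\nu\int_{K_1B}|Xh|^2.
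\]
\end{lemma}

\begin{proof}
Fix $\theta\in(0,1/2)$ with $\theta^\beta\le\kappa/2$. Let $\rho_i:=\theta^i\rho_0$ and $\rho_0:=C_1\gamma^{1/n_0}r$. For $y\in K_0B$, put $B_i:=B(y,\rho_i)$, and let $a_i$ be the smallest median of $h$ on $B_i^-$. We take $C_1$ so large that $m(B_0^-)\ge2\gamma m(B)$; then $a_0=0$.

The balls $B_i^-$ and $B_{i+1}^-$ lie in $B_i$ and have measure comparable to $m(B_i)$. Moreover, $t<t(y)-\kappa\rho_i^\beta$ on the first and $t>t(y)-\kappa\rho_i^\beta/2$ on the second. If $a_{i+1}>a_i$, apply (P) on $B_i$, with a structural $\tau$, to $f=(h-a_i)/(a_{i+1}-a_i)$ and $F=-AXf$. This gives
\[
(a_{i+1}-a_i)_+^2\le\frac{C\rho_i^\beta}{m(B_i)}\int_{KB_i}|Xh|^2.
\]
Here $K$ is structural, and $\gamma_0$ is chosen so that $K\rho_0\le r$. If $y$ is a Lebesgue point of $h$, then $a_i\to h(y)$. Hence, by the Cauchy--Schwarz inequality,
\[
h(y)^2\le C\sum_{i\ge0}\theta^{-i\alpha/2}\frac{\rho_i^\beta}{m(B(y,\rho_i))}\int_{B(y,K\rho_i)}|Xh|^2.
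\]
Let $\psi$ be the cutoff of $B$. As $\alpha\le\beta$, the function $\sigma:=\sigma_\psi+r^{-\beta}\one_{K_0B}$ satisfies the bound in (C) with constant $C_0+1$. Integrating against $\sigma$ and using Fubini's theorem and (D), we find
\[
\int h^2\sigma\le C\sum_{i\ge0}\theta^{-i\alpha/2}\Big(\frac{\rho_i}r\Big)^\alpha\int_{K_1B}|Xh|^2\le C\gamma^{\alpha/n_0}\int_{K_1B}|Xh|^2.
\]
Together with Lemma \ref{cacc}(i), this proves the lemma with $\nu:=\alpha/n_0$.
\end{proof}

De Giorgi's iteration now applies.

\begin{lemma}\label{DG}
For each $E\ge1$ there is $\epsilon(E)>0$ as follows. Let $B$ have radius $r$, let $k>0$, and let $u$ be a subsolution in $2B$. If
\[
\int_{2B}|Xu_+|^2\le Ek^2r^{-\beta}m(B)\quad\text{and}\quad m(2B\cap\{u>k\})\le\epsilon(E)m(B),
\]
then $u\le2k$ in $B$. In particular, subsolutions are locally bounded above.
\end{lemma}

\begin{proof}
Let $B_i:=(1+2^{-i})B$, $h_i:=(u-(2-2^{-i})k)_+$, and
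\[
a_i:=\frac{m(B_i\cap\{h_i>0\})}{m(B)},\qquad e_i:=\frac{r^\beta}{k^2m(B)}\int_{B_i}|Xh_i|^2.
\]
Cover $B_{i+1}$ by balls of radius $2^{-i-1}r/K_1$, centered in $B_{i+1}$, whose $K_1$-fold dilates have bounded overlap. Apply Lemma \ref{small} to $h_i$ on each of them, with $\gamma=C2^{in_0}a_i$, and sum. Since $|Xh_{i+1}|\le|Xh_i|$ and $h_i\ge2^{-i-1}k$ on $\{h_{i+1}>0\}$, there is a structural $b>1$ such that
\[
a_{i+1}+e_{i+1}\le b^{i+1}a_i^\nu e_i\quad\text{whenever}\quad b^{i+1}a_i\le1.
\]
Put $p:=b^{1/\nu}$ and $y_*:=(bp)^{-1/\nu}$. Choose $\epsilon=\epsilon(E)$ with $b\epsilon\le1$ and $b\epsilon^\nu E\le y_*/p$. By induction, $a_i+e_i\le p^{-i}y_*$ for all $i\ge1$, and the proviso holds at each step. Thus $a_i\to0$, so $u\le2k$ in $B$. For the last assertion, take $B$ small and $k$ large.
\end{proof}

To propagate positivity, we use the logarithmic transform in the manner of Kruzhkov, as adapted to kinetic equations in \cite{WZ,GI}.

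\begin{lemma}\label{pos}
For each $\tau\in(0,1)$ there are $K\ge1$ and $c>0$ as follows. Let $B$ have radius $r$, let $s_0<s<s_4\le\infty$, and let $u\ge0$ be a supersolution in $KB\cap\{s_0<t<s_4\}$. If $m(B\cap\{s_0<t<s,\ u\ge1\})\ge\tau m(B)$, then $u\ge c$ in $B\cap\{s+\tau r^\beta<t<s_4\}$.
\end{lemma}

\begin{proof}
Multiply $u$ by a smooth nondecreasing function of $t$ with values in $[0,1]$, which vanishes near $s_0$ and equals $1$ shortly afterwards, and extend by zero. We may thus assume that $u$ is a supersolution in $KB\cap\{t<s_4\}$ and that $m(B\cap\{t<s,\ u\ge1\})\ge\tau m(B)/2$.

Let $G(a):=-\log(1-(1-a)_+^3)$ for $a>0$. This function is $C^2$ and nonincreasing, it vanishes on $[1,\infty)$, $G(0+)=\infty$, and $G''\ge(G')^2$. Fix $s'<s_4$ and a smooth nonincreasing $\zeta:\R\to[0,1]$ that equals $1$ on $(-\infty,s']$ and vanishes near and beyond $s_4$. For $\varepsilon\in(0,1)$, put $h:=\zeta(t)G(u+\varepsilon)$ and $N:=G(\varepsilon)$. By \eqref{chain} applied to $-u$,
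\[
0\le h\le N\quad\text{and}\quad\cL_Ah\le-\Lambda^{-1}|Xh|^2\quad\text{in }KB.
\]

Choose $\delta$ with $(2\delta)^\beta=\tau/2$. For $y\in B\cap\{t>s+\tau r^\beta\}$, the ball $B':=B(y,\delta r)$ satisfies $2B'\subset2B\cap\{t>s+\tau r^\beta/2\}$. By (D), there is $\tau_1>0$, depending only on $\tau$ and structural constants, such that
\[
\tau_12^\beta\le\tau/2\quad\text{and}\quad\tau_1m(2B)\le\min\{\tau m(B)/2,\ \epsilon(1)m(B')\}.
\]
Let $K_2$ be the dilation in (P) for $\tau_1$, and take $K:=2K_0K_2+1$. Lemma \ref{cacc}(ii) and \eqref{mass} give
\begin{equation}\label{logen}
\int_{2K_2B}|Xh|^2\le C_\tau(1+N)r^{-\beta}m(B).
\end{equation}
Note that $h=0$ on $\{u\ge1\}$. If $N$ is large in terms of $\tau$, then \eqref{logen} and (P), applied on $2B$ to $f=4h/N$, force
\[
m(2B'\cap\{h\ge N/4\})<\tau_1m(2B)\le\epsilon(1)m(B').
\]
For large $N$, \eqref{logen} also gives the energy hypothesis of Lemma \ref{DG} on $B'$, with $E=1$ and $k=N/4$. Fix such an $N$. Then $h\le N/2$ in $B'$, so $G(u+\varepsilon)\le G(\varepsilon)/2$ in $B'\cap\{t<s'\}$. This bounds $u$ below by a positive constant independent of $y$ and $s'$.
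\end{proof}

The final step is the argument of Landis and of Krylov and Safonov \cite{KS}.

\begin{theorem}\label{suff}
If {\rm(D)}, {\rm(P)}, and {\rm(C)} hold, then $\cL_A$ satisfies {\rm(H)} for every elliptic $A$.
\end{theorem}

\begin{proof}
Let $\tau$, $B$, $s_0,\dots,s_4$, and $u$ be as in (H), with $K$ to be chosen large. Write $Q^-:=B\cap\{s_1<t<s_2\}$, and let $I$ be the infimum in (H). Fix $\Gamma\ge2$ with $\kappa\Gamma^\beta\ge2$, and put
\[
\delta:=\frac{r(\tau/2)^{1/\beta}}{2\Gamma},\qquad U:=\{y:d(y,Q^-)<\delta\}.
\]
For $y\in U$, the ball $B(y,\Gamma\delta)$ lies in $2B\cap\{s_1-\tau r^\beta/2<t<s_2+\tau r^\beta/2\}$.

\emph{Step 1.} We show that there is a structural $\gamma>0$ with the following property. Let $\eta\in(0,1)$, $y\in U$, and $\rho\le\delta$. If $u\ge k>0$ on a set $Z_0\subset B(y,\rho)$ with $m(Z_0)\ge\eta m(B(y,\rho))$, and $K$ is large in terms of $\eta$ and $\tau$, then
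\begin{equation}\label{spread}
I\ge c_{\eta,\tau}(\rho/r)^\gamma k.
\end{equation}
Let $\rho_i:=\Gamma^i\rho$, let $l$ be the largest integer with $\rho_l\le\delta$, and let $Z_i:=B(y,\rho_i)^+$ for $i\ge1$. Then $t<t(y)+\rho_i^\beta$ on $Z_i$ and $t>t(y)+2\rho_i^\beta$ on $Z_{i+1}$. Lemma \ref{pos} on $B(y,\rho_{i+1})$ therefore gives
\[
\inf_{Z_{i+1}}u\ge c_i\inf_{Z_i}u\qquad(0\le i\le l).
\]
Here $c_0$ depends on $\eta$, while $c_i$ for $i\ge1$ is one fixed structural constant. Since $\rho_{l+1}>\delta$, Lemma \ref{pos} on $2B$ gives $I\ge c_\tau\inf_{Z_{l+1}}u$. As $l\le\log_\Gamma(r/\rho)$, \eqref{spread} follows.

\emph{Step 2.} Let $D:=\delta-d(\cdot,Q^-)$ and $S:=\sup_U(D/\delta)^\gamma u$. By Lemma \ref{DG}, $S<\infty$, and we may assume that $S>0$. Choose $y\in U$ such that $(D/\delta)^\gamma u>S/2$ on a set of positive measure in each neighborhood of $y$. Put
\[
k:=S\Big(\frac{\delta}{D(y)}\Big)^\gamma,\qquad\rho:=\frac{D(y)}{4K_0+2},\qquad B':=B(y,\rho).
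\]
Then $\sup_{B'}u\ge k/2$, and $u\le2^\gamma k$ in $(2K_0+1)B'$. By Lemma \ref{cacc}(i) and \eqref{mass},
\[
\int_{2B'}|Xu|^2\le Ck^2\rho^{-\beta}m(B')
\]
with a structural $C$. The conclusion of Lemma \ref{DG} at the level $k/8$ fails on $B'$. Hence $m(2B'\cap\{u>k/8\})\ge\eta m(2B')$ for a structural $\eta>0$. Now \eqref{spread} gives
\[
I\ge c_\tau(\rho/r)^\gamma k\ge c_\tau S\ge c_\tau\sup_{Q^-}u.\qedhere
\]
\end{proof}

We turn to the converse. Until the proof of Theorem \ref{main}, $\cL=\cL_A$ is a fixed operator satisfying (H), and (D) is assumed only where stated. We first record the usual decay of oscillation.

\begin{lemma}\label{oscl}
There are $\theta,\vartheta\in(0,1)$ such that $\osc_{\theta B}u\le\vartheta\osc_Bu$ for each ball $B$ and each bounded solution $u$ in $B$.
\end{lemma}

\begin{proof}
Take $\tau=\kappa/2$ in (H) and write $B=KB'$, where $B'=B(z,\rho)$. Apply (H) to $u-\inf_Bu$ and $\sup_Bu-u$, with $s_1=t(z)-\rho^\beta$, $s_2=t(z)-\kappa\rho^\beta$, $s_3=t(z)-\kappa\rho^\beta/2$, and $s_4=\infty$. The earlier set contains $(B')^-$, and the later set contains $\theta B$ for small $\theta$. Adding the two inequalities gives $\osc_Bu\le C(\osc_Bu-\osc_{\theta B}u)$.
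\end{proof}

Resolvents can be constructed without identifying any boundary condition.

\begin{lemma}\label{res}
For each ball $\Omega$ and each $\lambda>0$, there is a positive linear map $P=P_{\Omega,\lambda}$ from $L^\infty(\Omega)$ to $\cV(M)$ such that $P1\le1$, $Pf$ and $XPf$ vanish outside $\Omega$, and
\[
(\cL+\lambda)Pf=\lambda f\ \text{ in }\Omega,\qquad\int|XPf|^2\le\Lambda\lambda\int_\Omega f^2.
\]
If $f\ge0$, then $(\cL+\lambda)Pf\le\lambda f\one_\Omega$ in $M$ and, for each finite union of intervals $J\subset\R$,
\begin{equation}\label{time}
\int_{\{t\in J\}}Pf\le\int_\Omega q_J(t)f,\quad\text{where}\quad q_J(a):=\lambda\int_{J\cap(a,\infty)}e^{-\lambda(b-a)}\,db.
\end{equation}
In particular, $\int Pf\le\int_\Omega f$.
\end{lemma}

\begin{proof}
Fix a Riemannian metric on $M$, and let $\varepsilon>0$. Since $\int uYu=0$ on $H^1_0(\Omega)$, the Lax--Milgram lemma gives $u=P_\varepsilon f\in H_0^1(\Omega)$, extended by zero, such that
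\[
\int(\varphi Yu+AXu\cdot X\varphi+\varepsilon\nabla u\cdot\nabla\varphi+\lambda u\varphi)=\lambda\int f\varphi\qquad(\varphi\in H^1_0(\Omega)).
\]
Testing with $(-u)_+$ and $(u-1)_+$ shows that $P_\varepsilon$ is positive and $P_\varepsilon1\le1$. Testing with $u$ gives $\|u\|_2\le\|f\|_2$ and $\Lambda^{-1}\|Xu\|_2^2+\varepsilon\|\nabla u\|_2^2\le\lambda\|f\|_2^2$. If $f\ge0$ and $0\le\varphi\in C_c^\infty(M)$, test with $\varphi\min\{u/\delta,1\}$ and let $\delta\to0$. It follows that the left side above is at most $\lambda\int_\Omega f\varphi$.

Now let $\varepsilon\to0$ along a sequence for which $P_\varepsilon$ converges in the weak operator topology of $L^2(\Omega)$. The limit has all the stated properties except possibly \eqref{time}. To obtain \eqref{time}, test the inequality in $M$ with smooth approximations of $q_J(t)$, cut off away from $\overline\Omega$, and use $\lambda q_J-q_J'=\lambda\one_J$.
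\end{proof}

\begin{lemma}\label{decay}
For each $\varepsilon>0$ there is $L(\varepsilon)\ge1$ as follows. If $B$ has radius $r$, $\lambda\ge L(\varepsilon)r^{-\beta}$, $|u|\le1$, and $(\cL+\lambda)u=0$ in $B$, then $|u|\le\varepsilon$ in $\frac12B$.
\end{lemma}

\begin{proof}
Let $\rho:=\lambda^{-1/\beta}$ and let $K$ correspond to $\tau=\kappa/2$ in (H). For $y\in M$, put $\Omega:=B(y,K\rho)$, $P:=P_{\Omega,\lambda}$, and $s:=t(y)-\kappa\rho^\beta/2$. The function
\[
e^{\lambda(t-s)}P\one_{\{t<s\}}+\big(1-e^{\lambda(t-s)}\big)_+
\]
is a nonnegative solution of $\cL$ in $\Omega$, and it is at least $1-e^{-\kappa/2}$ on $B(y,\rho)^-$. By (H), it is bounded below on $B(y,\rho)\cap\{t>s\}$. Hence $P1\ge c_1$ in a neighborhood of $y$, with $c_1>0$ structural.

Suppose that $2\Omega\subset B$, and let $S:=\sup_{2\Omega}|u|$. The functions $SP1-S\pm u$ are subsolutions of $\cL+\lambda$ in $2\Omega$, and they are nonpositive outside $\Omega$. By the comparison principle, $|u|\le(1-c_1)S$ near $y$. So the supremum of $|u|$ over a ball concentric with $B$ drops by the factor $1-c_1$ whenever the radius is reduced by $2K\rho$. Since $\rho\le L(\varepsilon)^{-1/\beta}r$, iteration proves the lemma.
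\end{proof}

We can now recover the three conditions.

\begin{lemma}\label{doubling}
If $\cL^*$ also satisfies {\rm(H)}, then {\rm(D)} holds.
\end{lemma}

\begin{proof}
We claim that, for $B=B(z,r)$ and $R\ge1$,
\begin{equation}\label{fwd}
m\big(RB\cap\{t>t(z)+r^\beta\}\big)\le C_R\,m(B).
\end{equation}
Let $L:=\max\{L(1/10),2,2^\beta\}$ and $\lambda:=Lr^{-\beta}$. Let $K$ correspond to $\tau=\kappa L^{-1}R^{-\beta}$ in (H), and put $\phi:=P_{KRB,\lambda}\one_{B\cap\{t<t(z)\}}$. Lemma \ref{decay} applies in $B$ to $\phi-\min\{1,e^{-\lambda(t-t(z))}\}$. Thus $\phi\ge e^{-1}-1/10>1/4$ on $B(z,\lambda^{-1/\beta})^+$, a ball on which $\kappa/\lambda<t-t(z)<1/\lambda$. The function $e^{\lambda(t-t(z))}\phi$ is a nonnegative solution in $KRB\cap\{t>t(z)\}$. By (H) on $RB$, $\phi\ge c_R$ on the set in \eqref{fwd}. Since $\int\phi\le m(B)$, the claim follows.

Choose $R$ with $\kappa R^\beta\ge2^\beta+1$ and a point $y\in(RB)^-$. Then
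\[
2B\subset B(y,(R+2)r)\cap\{t>t(y)+r^\beta\},\qquad B(y,r)\subset(R+1)B\cap\{t<t(z)-r^\beta\}.
\]
By \eqref{fwd} and its analogue for $\cL^*$, $m(2B)\le Cm(B(y,r))\le Cm(B)$.
\end{proof}

\begin{lemma}\label{cutoffs}
If {\rm(D)} holds, then {\rm(C)} holds with $K_0=3$.
\end{lemma}

\begin{proof}
Let $B$ have radius $r$, let $\lambda:=L(1/4)r^{-\beta}$, and let $\phi:=P_{6B,\lambda}\one_{2B}$. Applying Lemma \ref{decay} to $1-\phi$ and to $\phi$ on balls of radius $r$, we see that $\phi\ge3/4$ in $B$ and $\phi\le1/4$ in $5B\setminus3B$. Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $[0,1/4]$ and to $1$ on $[3/4,1]$. By the equality case of Lemma \ref{calc}(i), $\psi:=\Theta(\phi)\one_{4B}$ is a cutoff with $\one_B\le\psi\le\one_{3B}$ and
\begin{equation}\label{sig}
\sigma_\psi\le C(|X\phi|^2+\lambda)\one_{3B}.
\end{equation}
Lemma \ref{res} now gives \eqref{mass} for this cutoff.

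For $y\in4B$ and $\rho\le r$, let $\omega(\rho):=\osc_{B(y,\rho)}\phi$. Put $\lambda':=\rho^{-\beta}$ and
\[
\phi_1:=\frac1{\lambda'}e^{\lambda'(t-t(y))}P_{B(y,\rho),\lambda'}\big(e^{-\lambda'(t-t(y))}\cL\phi\big).
\]
Since $|\cL\phi|\le\lambda$ in $6B$, we have $|\phi_1|\le e^2\lambda\rho^\beta$, and $\phi-\phi_1$ is a solution in $B(y,\rho)$. Lemma \ref{oscl} gives $\omega(\theta\rho)\le\vartheta\omega(\rho)+C(\rho/r)^\beta$. Therefore $\omega(\rho)\le C(\rho/r)^\alpha$ for a structural $\alpha\in(0,\beta]$.

If $\rho\le r/4$, apply Lemma \ref{cacc}(i) to $h=\phi-\inf_{B(y,4\rho)}\phi$, using the cutoff of $B(y,\rho)$ just constructed. By \eqref{mass} and (D),
\[
\int_{B(y,\rho)}|X\phi|^2\le C\big(\omega(4\rho)^2\rho^{-\beta}+\lambda\big)m(B(y,\rho))\le C\Big(\frac\rho r\Big)^\alpha\frac{m(B(y,\rho))}{\rho^\beta}.
\]
With \eqref{sig}, this is the bound in (C). For $r/4<\rho\le r$, the bound follows from \eqref{mass} and (D). For $y\notin4B$, it is trivial.
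\end{proof}

\begin{lemma}\label{poincare}
If {\rm(D)} holds, then {\rm(P)} holds.
\end{lemma}

\begin{proof}
Fix $\tau\in(0,1)$, a ball $B=B(z,r)$, $s\in\R$, and a set $Z\subset B\cap\{t<s\}$ with $m(Z)\ge\tau m(B)$.

\emph{Step 1.} We find $K$, $L$, and $c$, depending only on $\tau$ and structural constants, such that, with $\lambda:=Lr^{-\beta}$ and $P:=P_{KB,\lambda}$,
\begin{equation}\label{barrier}
\phi:=P\one_Z\ge c\quad\text{in }B\cap\{t>s+\tau r^\beta\}.
\end{equation}
Let $\varepsilon:=\tau/(8C_D)$ and $N:=\lceil1/\varepsilon\rceil$. Dividing $2B\setminus B$ into $N$ shells, we find concentric balls $B\subset U'\subset U\subset2B$ whose radii differ by $r/N$ and for which $m(U\setminus U')\le\varepsilon m(2B)$. Choose $L\ge N^\beta L(\varepsilon)$ with $e^{-L\tau/2}\le1/4$. For any $K\ge2$, Lemma \ref{decay} gives $P\one_U\ge1-\varepsilon$ in $U'$. Hence
\begin{equation}\label{retain}
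\int_U\phi\ge\int_{U'}P\one_U-\int P\one_{U\setminus Z}\ge(1-\varepsilon)m(U')-m(U\setminus Z)\ge\frac34m(Z).
\end{equation}
For $i\ge0$, put
\[
a_i:=s-\frac i{8\lambda},\qquad Z_i:=Z\cap\{a_{i+1}\le t<a_i\},\qquad J_i:=\Big(a_i+\frac1{8\lambda},\ s+\frac{\tau r^\beta}2\Big).
\]
At most $16L+2$ of the sets $Z_i$ are nonempty. On $Z_i$ we have $q_{\R\setminus J_i}(t)\le1/4+e^{-L\tau/2}\le1/2$. So \eqref{time} and \eqref{retain} give
\[
\sum_i\int_{U\cap\{t\in J_i\}}P\one_{Z_i}\ge\frac14m(Z).
\]
Thus, for some $i$, the supremum of $P\one_{Z_i}$ over $2B\cap\{t\in J_i\}$ is at least $c$. The function $e^{\lambda(t-t(z))}P\one_{Z_i}$ is a nonnegative solution in $KB\cap\{t>a_i\}$. Apply (H) on $2B$ with $s_0=a_i$, $(s_1,s_2)=J_i$, and $s_3=s+\tau r^\beta$. The lag parameter is $2^{-\beta}\min\{1/(8L),\tau/2\}$, and this determines $K$. Since $\phi\ge P\one_{Z_i}$, we obtain \eqref{barrier}.

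\emph{Step 2.} Let $f$ and $F$ be as in (P), with $Yf\le X^*F$ in $(K+1)B$, and take $Z:=B\cap\{t<s,\ f\le0\}$. Let $h:=\Theta(f)$, where $\Theta$ is smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. By Lemmas \ref{calc}(i) and \ref{res},
\begin{align*}
Yh^2&\le X^*\big(2h\Theta'(f)F\big)+C|F||Xf|,\\
Y\phi^2&\le X^*(-2\phi AX\phi)-2AX\phi\cdot X\phi+2\lambda\phi(\one_Z-\phi).
\end{align*}
Apply Lemma \ref{calc}(ii) to $h^2$ and $\phi^2$. Since $h=0$ on $Z$,
\[
\int h^2\big(\Lambda^{-1}|X\phi|^2+\lambda\phi^2\big)\le C\int\big[h\phi|X\phi|(|F|+|Xf|)+\phi^2|F||Xf|\big].
\]
Young's inequality absorbs the terms containing $X\phi$. By \eqref{barrier}, and because $h=1$ on $\{f\ge1\}$,
\[
c^2\lambda\tau m(B)\le\lambda\int h^2\phi^2\le C\int_{KB}(|Xf|^2+|F|^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{doubling} shows that (i) implies (ii). Lemmas \ref{cutoffs} and \ref{poincare} show that (ii) implies (iii). Conditions \eqref{geom}, (D), (P), and (C) are preserved when $(Y,t)$ is replaced by $(-Y,-t)$: in (P) replace $f$ by $1-f$, and in (C) replace $(j,g)$ by $(-j,-g)$. Hence Theorem \ref{suff} shows that (iii) implies (iv). Finally, (iv) clearly implies (i).
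\end{proof}

\begin{remark}\label{nodoubling}
Condition (D) cannot be dropped from (ii). On $M=\R^2$ with the parabolic metric, let $dm=e^{x-t}\,dx\,dt$, $X=\partial_x$, and $Y=\partial_t+\partial_x$. For a constant $a>0$, we have $\cL_a=\partial_t+(1-a)\partial_x-a\partial_x^2$. So $\cL_1$ is the heat operator and satisfies (H). But $\cL_2$ has the positive solution $e^{-x/4-t/8}$, which violates (H) on large balls.
\end{remark}

\section{Proof of Theorem \ref{weighted}}\label{s3}

In this section, we take
\[
M:=\R^{1+2n},\qquad dm:=\mu\,dz,\qquad X:=(w/\mu)^{1/2}\nabla_v,
\]
so that \eqref{wk} reads $\cL_Au=0$. The class $\cV$ consists of the $f\in L^2_\loc(\mu)$ with $\nabla_vf\in L^2_\loc(w)$. With $S:=-(\mu w)^{1/2}F$, the relation $Yf\le X^*F+g$ means $Y(\mu f)\le\dv_vS+\mu g$, and
\[
(|Xf|^2+|F|^2)\,dm=\big(w|\nabla_vf|^2+w^{-1}|S|^2\big)\,dz.
\]

In case (a), $m$ and $X$ are not smooth. However, the proofs of Theorem \ref{suff} and Lemma \ref{oscl} use smoothness only through Lemma \ref{calc}(i) and \eqref{test}. Our cutoffs will be smooth with $j=0$, and then \eqref{test} follows by testing with $\psi^2$. So only the chain rule has to be checked. As in \cite{N}, we mollify in the transported variables.

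\begin{lemma}\label{roughchain}
Lemma \ref{calc}{\rm(i)} holds in case {\rm(a)}.
\end{lemma}

\begin{proof}
Let $\mathcal Q\subset\R^{1+n}$ be a cube and let $V\subset\R^n$ be a ball. Then $\mathcal Q\times V$ lies in a kinetic box of comparable volume, with a constant depending only on $n$ and $\sup_V|v|$. By \eqref{A2} and Lebesgue differentiation, $w$ is an $A_2$ weight in $(t,x)$ for almost every $v$, and a local $A_2$ weight in $v$ for almost every $(t,x)$, with locally bounded constants. The maximal operator is bounded on $L^2$ with an $A_2$ weight. Hence mollification in either group of variables converges in $L^2_\loc(w)$ and in $L^2_\loc(w^{-1})$.

Let a subscript $\varepsilon$ denote mollification in $(t,x)$. This operation commutes with $Y$, $\nabla_v$, and multiplication by $\mu(v)$. Thus
\[
\mu Yf_\varepsilon\le\dv_vS_\varepsilon+\mu g_\varepsilon,\qquad Yf_\varepsilon\in L^2_\loc(\mu).
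\]
For $0\le\varphi\in C_c^\infty$, the function $\Theta'(f_\varepsilon)\varphi$ is bounded and nonnegative, and its $v$-gradient is in $L^2(w)$. By a further mollification, it is an admissible test function. This gives the chain rule for $(f_\varepsilon,S_\varepsilon,g_\varepsilon)$. Finally, let $\varepsilon\to0$. We have $f_\varepsilon\to f$ in $L^2_\loc(\mu)$, $\nabla_vf_\varepsilon\to\nabla_vf$ in $L^2_\loc(w)$, $S_\varepsilon\to S$ in $L^2_\loc(w^{-1})$, and $g_\varepsilon\to g$ in $L^1_\loc(\mu)$, so each term converges along a subsequence.
\end{proof}

Next, we construct the metric. The function $\Phi$ is continuous. By \eqref{scale}, for each $z$ and $T$ we can therefore choose $R(z,T)$ with $\Phi(z;T,R(z,T))=1$, and any two choices are comparable. Put $Q_T(z):=Q(z;T,R(z,T))$.

\begin{lemma}\label{metric}
There are $\beta\ge1$ and a metric $d$, inducing the Euclidean topology and having compact closed balls, such that
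\begin{equation}\label{balls}
Q_{r^\beta/C}(z)\subset B(z,r)\subset Q_{Cr^\beta}(z)
\end{equation}
and \eqref{geom}, {\rm(D)}, and {\rm(C)} hold, the last with smooth cutoffs and $j=0$. All constants depend only on $n$, $W$, and $\varepsilon_0$.
\end{lemma}

\begin{proof}
If $z'\in Q(z;T,R)$, then $z\in Q(z';2T,2R)$ and $Q(z';T,R)\subset Q(z;2T,2R)$. By \eqref{A2}, both weights are doubling on these boxes. Hence $\Phi(z;T,R)$ changes by at most a bounded factor when $T$ or $R$ is doubled, or when $z$ moves within $Q(z;T,R)$. Combining this with \eqref{scale}, we find $0<a\le b$ such that
\begin{equation}\label{radii}
C^{-1}\theta^b\le\frac{R(z,\theta T)}{R(z,T)}\le C\theta^a\quad(0<\theta\le1),\qquad C^{-1}\le\frac{R(z',T)}{R(z,T)}\le C\quad(z'\in Q_T(z)).
\end{equation}
It follows that $Q_T(z)\subset Q_{T'}(z)$ for $T'\ge CT$. It also follows that $z'\in Q_T(z)$ implies $z\in Q_{CT}(z')$ and $Q_T(z')\subset Q_{CT}(z)$. Therefore
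\[
\delta(z,z'):=\inf\{T:z'\in Q_T(z)\text{ and }z\in Q_T(z')\}
\]
is a quasi-metric, and $\delta(z,z')\ge|t-t'|$. By the theorem of Mac\'ias and Segovia \cite{MS}, there are $\beta\ge1$ and a metric $d$ with $\delta\le d^\beta\le C\delta$, where $\beta$ and $C$ depend only on the quasi-triangle constant. This gives \eqref{balls}, and hence the topological assertions and (D). The points $(t\pm T/2,\,x\pm Tv/2,\,v)$ belong to $Q_T(z)$. With $T$ a small multiple of $r^\beta$, small balls around them serve as $B^\pm$ in \eqref{geom}.

For $B=B(z_0,r)$, let $T:=Cr^\beta$ as in \eqref{balls} and $R:=R(z_0,T)$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and is supported in $[0,2)$, and put
\[
\psi:=\chi\Big(\frac{|t-t_0|}T\Big)\,\chi\Big(\frac{|x-x_0-(t-t_0)v_0|}{TR}\Big)\,\chi\Big(\frac{|v-v_0|}R\Big).
\]
Then $\psi=1$ on $B$, and $\psi$ is supported in $K_0B$ for a structural $K_0$. With $j=0$ and $g=Y\psi$, we have $\sigma_\psi\le C(T^{-1}+R^{-2}w/\mu)$. Suppose that $B(y,\rho)$ meets $K_0B$ and $\rho\le r$. Let $T':=C\rho^\beta$, $R':=R(y,T')$, and $Q':=Q_{T'}(y)$. As $Q'$ is intrinsic,
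\[
\int_{B(y,\rho)}\sigma_\psi\,dm\le C\Big(\frac{\mu(Q')}T+\frac{w(Q')}{R^2}\Big)=C\Big(\frac{T'}T+\frac{(R')^2}{R^2}\Big)\frac{\mu(Q')}{T'}.
\]
By \eqref{radii}, $R'\le C(\rho/r)^{a\beta}R$. This proves (C).
\end{proof}

To verify (P), we need a velocity averaging lemma of the type proved by DiPerna, Lions, and Meyer \cite{DLM}. We include a short proof of the form that we use.

\begin{lemma}\label{avg}
Let $1<p\le2$. Suppose that $Yh_k=\dv_vS_k+\nu_k$, where $h_k$, $S_k$, and $\nu_k$ are supported in a fixed compact set and are bounded in $L^p$, in $L^1$, and in the space of measures, respectively. Then the functions $\int h_k\,dv$ are precompact in $L^1(\R^{1+n})$.
\end{lemma}

\begin{proof}
Drop the index $k$, and write $h^s(t,x,v):=h(t-s,x-sv,v)$. For $\delta>0$,
\[
h=\frac1\delta\int_0^\delta h^s\,ds+\int_0^\delta\Big(1-\frac s\delta\Big)\big(\dv_v(S^s)+s\dv_x(S^s)+\nu^s\big)\,ds.
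\]
Integrate in $v$, and apply a Littlewood--Paley projection in $(t,x)$ to frequencies of size $N\ge1$. Take $\delta:=N^{-2/3}$. The second term is then bounded in $L^1$ by $C(\delta+\delta^2N)\le CN^{-1/3}$.

The map from $h$ to the first term is bounded on $L^1$. On $L^2$ its norm is at most $C(\delta N)^{-1/2}$. Indeed, this follows from Plancherel's theorem, the Cauchy--Schwarz inequality in $v$, and the bound
\[
\int_{|v|\le C}\frac{dv}{(1+\delta|\omega+v\cdot\xi|)^2}\le\frac C{\delta N}\qquad\text{for }|(\omega,\xi)|\ge N/2.
\]
By interpolation, the first term is bounded in $L^p$ by $CN^{-(p-1)/(3p)}$. Summing over dyadic $N$, we see that the high frequencies of $\int h_k\,dv$ are uniformly small in $L^1_\loc$. The low frequencies are precompact by the Arzel\`a--Ascoli theorem.
\end{proof}

The following compactness argument is modeled on those in \cite{GIMV,N}. Here the limit is identified through $Y\mu=0$ alone.

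\begin{lemma}\label{kinP}
Condition {\rm(P)} holds, with constants depending only on $n$, $W$, $\varepsilon_0$, and $\tau$.
\end{lemma}

\begin{proof}
By \eqref{balls} and \eqref{radii}, it suffices to prove (P) with intrinsic boxes in place of balls. The change of variables
\[
(t,x,v)\mapsto(t_0+Tt,\ x_0+Ttv_0+TRx,\ v_0+Rv)
\]
preserves the family of kinetic boxes and each of the cases (a) and (b). After this change and multiplication of the weights by constants, an intrinsic box becomes $Q:=Q(0;1,1)$ with $\mu(Q)=w(Q)=1$, and the energy is multiplied by $T/\mu(Q(z_0;T,R))$. So we must bound the energy below by a constant. We take $\widetilde Q:=Q(0;4/\tau,4/\tau)$ as the enlarged box.

If there is no such bound, we obtain normalized weights $\mu_k$ and $w_k$, times $s_k\to s$, and functions $f_k$ and $S_k$ with $Y(\mu_kf_k)\le\dv_vS_k$ and
\[
\int_{\widetilde Q}\big(w_k|\nabla_vf_k|^2+w_k^{-1}|S_k|^2\big)\,dz\to0.
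\]
Moreover, $f_k\le0$ on a set $Z_k^-\subset Q\cap\{t<s_k\}$ and $f_k\ge1$ on a set $Z_k^+\subset Q\cap\{t>s_k+\tau\}$, where $\mu_k(Z_k^\pm)\ge\tau$. We pass to subsequences freely.

By \eqref{A2}, the functions $w_k^{\pm1}$ and $\mu_k^{\pm1}$ are bounded in $L^1(\widetilde Q)$. The boxes $Q(z;\rho^2,\rho)$ are comparable to the balls of a space of homogeneous type, on which $A_2$ weights satisfy a reverse H\"older inequality \cite{ST}. Hence $\mu_k$ is bounded in $L^p(\widetilde Q)$ for some $p\in(1,2]$. It follows that $|Z_k^\pm|\ge c$, and that $\mu_k\rightharpoonup\mu_\infty$ in $L^p(\widetilde Q)$ with $Y\mu_\infty=0$. Also $\mu_\infty>0$ almost everywhere, because $|E|^2\le\mu_k(E)\mu_k^{-1}(E)$ for measurable $E$.

Replace $f_k$ by $\Theta(f_k)$, with $\Theta$ as in Step 2 of the proof of Lemma \ref{poincare}. By the chain rule and the Cauchy--Schwarz inequality, we may assume that $0\le f_k\le1$ and
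\[
Y(\mu_kf_k)=\dv_vS_k+g_k-\nu_k,\qquad\nu_k\ge0,
\]
where $\nabla_vf_k$, $S_k$, and $g_k$ tend to $0$ in $L^1(\widetilde Q)$. Testing with a fixed function shows that the measures $\nu_k$ are locally bounded.

Let $U:=\{(t,x):|t|<1,\ |x|<1\}$ and $V:=\{|v|<2/\tau\}$, and let $\bar f_k(t,x)$ be the mean of $f_k$ over $V$. By the Poincar\'e inequality in $v$ and boundedness, $f_k-\bar f_k\to0$ in $L^q(U\times V)$ for each $q<\infty$. Fix a nonzero $\chi\in C_c^\infty(V)$ with $\chi\ge0$. Apply Lemma \ref{avg} to $\zeta\mu_kf_k$ and to $\zeta\mu_k$, where $\zeta\in C_c^\infty(\widetilde Q)$ equals $\chi(v)$ for $(t,x)\in U$. We find that both $\bar f_k\int\chi\mu_k\,dv$ and $\int\chi\mu_k\,dv$ converge in $L^1(U)$. The second limit is $\int\chi\mu_\infty\,dv$, which is positive almost everywhere. Hence $f_k\to\bar f$ in each $L^q(U\times V)$, for some function $\bar f=\bar f(t,x)$. Therefore
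\[
Y(\mu_\infty\bar f)\le0\quad\text{and}\quad Y\mu_\infty=0\quad\text{in }U\times V.
\]

In the coordinates $(t,x-tv,v)$, the field $Y$ is $\partial_t$. As $U$ is convex, $\mu_\infty$ is a positive constant on almost every characteristic in $U\times V$, and $\bar f$ is essentially nonincreasing along it. Any two points $(t,x),(t',x')\in U$ with $t'-t\ge\tau$ are joined by a characteristic with velocity in $V$. By Fubini's theorem, $\bar f(t',x')\le\bar f(t,x)$ for almost all such pairs. But $|Z_k^\pm|\ge c$ implies that both $U\cap\{t\le s,\ \bar f=0\}$ and $U\cap\{t\ge s+\tau,\ \bar f=1\}$ have positive measure. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
By Lemmas \ref{roughchain}, \ref{metric}, and \ref{kinP}, Theorem \ref{suff} applies, so $\cL_A$ satisfies (H). By \eqref{balls} and \eqref{radii}, an intrinsic box $Q(z_0;T,R)$ lies in a ball $B$ of radius $CT^{1/\beta}$, and each dilate $KB$ lies in $Q(z_0;K'T,K'R)$ with $K'$ depending only on $K$ and structural constants. This gives the stated Harnack inequality.

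Solutions are locally bounded by Lemma \ref{DG}. Iterating Lemma \ref{oscl}, we see that they are locally H\"older continuous with respect to $d$. By \eqref{balls} and \eqref{radii}, $d$ is locally bounded by a constant times a positive power of the Euclidean distance. This completes the proof.
\end{proof}

As an application, we obtain equations whose diffusion vanishes or blows up at a point in space.

\begin{corollary}\label{power}
Let $\mu=\mu(v)\in A_2(\R^n)$, let $|a|<1$, and let $A$ be elliptic. Then the conclusions of Theorem \ref{weighted} hold for
\[
\mu(v)(\partial_t+v\cdot\nabla_x)u=|x|^a\dv_v\big(\mu(v)A\nabla_vu\big).
\]
\end{corollary}

\begin{proof}
A kinetic box is the product of a ball in $v$ and a convex set $E$ in $(t,x)$. For a nonzero affine function $l$, convexity gives $|E\cap\{|l|\le\varepsilon\sup_E|l|\}|\le C\varepsilon|E|$. Applying this to the coordinates of $x$, we see that the mean of $|x|^{\pm a}$ over $E$ is comparable to $(\sup_E|x|)^{\pm a}$. So $w:=\mu(v)|x|^a$ satisfies \eqref{A2}, and $\Phi(z;T,R)$ is comparable to $TR^{-2}(|x|+T|v|+TR)^a$. Thus \eqref{scale} holds with $\varepsilon_0=1-|a|$.
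\end{proof}

\begin{remark}\label{sharp}
Condition \eqref{A2} alone is not sufficient. For $n\ge3$, the weights $\mu=1$ and $w=|v|^2$ satisfy \eqref{A2}. Yet $u=e^{(1-n)t}|v|^{-1}$ is a positive solution of \eqref{wk}, with $A$ the identity, and it is not locally bounded. Here $\Phi(0;T,R)$ does not depend on $R$, so \eqref{scale} fails.
\end{remark}

\end{document}
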